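# CHIRAL DE RHAM COMPLEX OF A DERIVED STACK

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Malikov, Schechtman and Vaintrob [MSV] attached to every smooth complex variety $X$ a sheaf $\Omega^{ch}_X$ of conformal vertex algebras. They proved that it is quasiisomorphic to the de Rham complex, and that it has $N=2$ supersymmetry when $X$ is Calabi–Yau. This note extends all three results to spaces which need be neither smooth nor schemes.

"Stack" will mean a derived stack, locally of finite presentation over $\mathbb C$, with a perfect cotangent complex $\mathbb L_X$. **This includes every derived Artin $n$-stack locally of finite presentation**, for instance quotient stacks, stacks of $G$-bundles, and moduli of complexes on smooth projective varieties. No embedding, global resolution or quasicompactness is assumed. For a perfect complex $N$ put
$$
\Phi(N)=\operatorname{Sym}\Big(\bigoplus_{k\ge0}N[-1]\,yq^k\ \oplus\ \bigoplus_{k\ge1}\big(Nq^k\oplus N^*q^k\oplus N^*[1]\,y^{-1}q^k\big)\Big),\tag{0.1}
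$$
where $q$ records conformal weight and $y$ records fermionic charge.

To each stack $X$ we attach an étale sheaf $\Omega^{ch}_X$ of dg conformal vertex algebras of central charge $0$, graded by charge and equipped with a chiral de Rham differential $d$. It has the following properties.

(a) Its component of weight zero is the derived de Rham algebra of $X$, and the embedding of this component is a quasiisomorphism of total complexes (Theorem 4.3).

(b) In each weight and charge it has a finite filtration, and the associated graded object is $\Phi(\mathbb L_X)$ (Theorem 4.3).

(c) If the class $c_1(\det\mathbb L_X)\in H^2(F^1DR(X))$ vanishes, then $\Omega^{ch}_X$ is a sheaf of topological vertex algebras whose rank is the virtual dimension of $X$ (Theorem 5.6). Here $F$ is the Hodge filtration.

(d) For a smooth variety it is the sheaf of [MSV] (Theorem 4.4).

The sheaf is defined up to quasiisomorphism, but its values are ordinary dg vertex algebras, in which the Virasoro and $N=2$ relations hold strictly. Perfectness of $\mathbb L_X$ is the natural limit of the construction. The Virasoro element is $dG$, where $G$ comes from the identity tensor in $\mathbb L_X^*\otimes\mathbb L_X$, and this tensor exists only for perfect complexes.

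Property (c) applies to all shifted symplectic stacks of even shift, such as the moduli of complexes on a K3 surface. For the classifying stack of a reductive group, the cohomology of $\Omega^{ch}$ is the vertex algebra of $N=4$ super Yang–Mills theory (Theorem 6.2). The hypothesis in (c) is necessary for smooth varieties, cf. 5.7. We do not prove its necessity for general stacks.

**0.2.** Earlier extensions start from a given presentation. They cover exterior algebras of vector bundles [GMS], orbifolds [FS], local complete intersections [MS], critical loci [Bo], and chiral differential operators on quotients of linear representations [Bu]. The chiral equivariant cohomology of [LL] is a different invariant, attached to a manifold with a group action. As far as we know, (a)–(c) are new already for smooth Artin $1$-stacks.

The difficulty is that $\Omega^{ch}$ is functorial only for étale maps, so it cannot be descended along a smooth atlas. Even adding an acyclic pair of variables to a resolution changes the Virasoro element. We overcome this in two steps. First, the finite coordinate systems on a formal neighbourhood form a contractible space once acyclic pairs may be added (Theorem 3.4). Second, the vertex algebra of an acyclic pair has a truncation which is augmented and still contains the $N=2$ generators. An infinite tail of such truncations makes every addition of variables a strictly conformal map.

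**0.3.** Notation and standard facts are collected in §1. In §2 we treat a formal disk with coordinates, and in §3 we remove the coordinates. The sheaf is constructed in §4 and its topological structure in §5. Classifying stacks are computed in §6.

**0.4.** Several ideas are borrowed. Viewing a stack as a flat family of formal disks is the formal geometry of [GK], in the form given to it in [Co] and [CPTVV]. The linear part of Theorem 3.4 is an argument from simple homotopy theory [W], and its nonlinear part is an induction in the manner of [Fe]. Lemma 1.4 is a variant of a theorem of Calaque and Safronov [CS], and rests on [Mo].

## §1. Recollections on vertex algebras and de Rham complexes

**1.0.** Complexes are cohomological, parity is degree modulo $2$, and signs follow the Koszul rule. The differential of a complex is denoted by $\delta$. "Algebra" means commutative dg algebra over $\mathbb C$.

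Filtrations are decreasing and indexed by $r\ge0$. Products and completions are taken in each degree. A filtered map is an *equivalence* if it is a quasiisomorphism on $\operatorname{gr}$. An equivalence of complete complexes is a quasiisomorphism.

**1.1.** A **pretopological vertex algebra** is a dg vertex algebra graded by weight $n\ge0$ and charge $p\in\mathbb Z$, both preserved by $\delta$, together with the following data.

* A derivation $d$ of degree $1$, charge $1$ and weight $0$, with $d^2=[\delta,d]=0$.
* A cocycle $G$ of degree $-1$, charge $-1$ and weight $2$. We require that $L=dG$ be a conformal vector of central charge $0$ defining the weights, that $G$ be primary, and that $G(z)G(w)$ be regular.

We write $\partial=L_{-1}$. A **topological structure** is a cocycle $J$ of degree $0$ such that $L,\ J,\ Q=-dJ,\ G$ satisfy the relations [MSV], (2.1), the operator $J_0$ is the charge, and $Q_0=d$.

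Since weights are nonnegative, the Borcherds identities are finite sums. So both kinds of objects are algebras over coloured operads. Inverting $\delta$-quasiisomorphisms, we get $\infty$-categories $\mathcal V$ and, for each rank, $\mathcal V^{top}$.

**1.2.** We use the following facts.

(a) Algebras over a coloured dg operad over $\mathbb C$ form a combinatorial model category, and homotopy limits are computed on underlying complexes [H]. A homotopy coherent diagram of them, indexed by an ordinary category, can be made strict, uniquely up to a chain of quasiisomorphisms ([Lu], 1.3.4.25).

(b) A small $\infty$-category is a localization of its ordinary category of simplices ([Ci], §7.3).

(c) A cocartesian fibration with weakly contractible fibres is a localization at the arrows in the fibres, because left Kan extension along it is computed fibrewise. Restriction along a localization is fully faithful on functor categories and does not change limits.

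(d) Let $\Omega_k$ be the algebra of polynomial forms on the $k$-simplex. The homotopy limit of a strict diagram $V$ on $I$ is represented by the Thom–Sullivan algebra
$$
TS(I,V)\subset\prod_{i_0\to\dots\to i_k}\Omega_k\otimes V(i_k)
$$
of families compatible with faces and degeneracies.

**1.3.** Affine schemes are derived and of finite presentation. For a map $T\to S$ of affine schemes, $DR(T/S)$ is the Hodge-completed derived de Rham complex. For a map of prestacks $Y\to X$ and a perfect complex $\mathcal F$ on $X$, put
$$
DR(Y/X;\mathcal F)=\lim_{(T\to S)\to(Y\to X)}DR(T/S)\otimes_{\mathcal O(S)}\mathcal F(S).\tag{1.1}
$$
We omit $\mathcal F$ if it is $\mathcal O$, and $X$ if it is a point.

The functor (1.1) takes colimits in $Y$ to limits. When $Y=X$, the arrows with $T=S$ are cofinal. Therefore, with $U$ running over affine schemes over $X$,
$$
\lim_U DR(U/X;\mathcal F)=R\Gamma(X,\mathcal F),\qquad \lim_U DR(U)=DR(X).\tag{1.2}
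$$

**1.4. Lemma.** *Let $X$ be a stack and $U\to X$ a map from an affine scheme. Then*
$$
\Gamma(U,\Lambda^p\mathbb L_{U/X}\otimes\Lambda^q\mathbb L_X)\ \simeq\ \lim_{(T\to S)\to(U\to X)}\Gamma(T,\Lambda^p\mathbb L_{T/S}\otimes\Lambda^q\mathbb L_S).
$$

Put $R[\epsilon]=R\oplus R[1]$. Let $Z(U/X)$ be the prestack whose $R$-points are the maps to $(U\to X)$ from the composite arrow
$$
\operatorname{Spec}R[\epsilon]\to\operatorname{Spec}R\to\operatorname{Spec}R[\epsilon].
$$
The group $\mathbb G_m^2$ acts by rescaling the two copies of $\epsilon$. The test arrow is an arrow of affine schemes, so $Z(U/X)=\operatorname{colim}Z(T/S)$ equivariantly.

By the definition of the cotangent complex, $Z(U/X)$ is the linear stack $R\mapsto\operatorname{Map}(N,R)$ over $U$, for $N=\mathbb L_{U/X}[-1]\oplus\mathbb L_X[-1]$. The same holds for $Z(T/S)$. In characteristic zero, the functions of weight $r$ on the linear stack of a perfect complex $N$ are $\operatorname{Sym}^rN$ ([Mo], §2.3). It remains to take functions of weight $(p,q)$. △

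Taking $q=0$, we get
$$
\operatorname{gr}DR(U/X;\mathcal F)=\operatorname{Sym}(\mathbb L_{U/X}[-1])\otimes\mathcal F|_U.\tag{1.3}
$$
Hence $DR(U/X;\mathcal F)$ satisfies étale descent in $U$. As a functor from perfect complexes to complete filtered $DR(U/X)$-modules, it is exact and symmetric monoidal.

## §2. Chiral de Rham complex of a formal disk

**2.1.** Let $A$ be a complete filtered algebra. Let $E=\bigoplus_jA\otimes_{A^0}E^j[-j]$ be a finite sum, where the $E^j$ are finitely generated projective $A^0$-modules. Put
$$
M=\prod_{n\ge0}\operatorname{Sym}_A^nE,
$$
with $E$ placed in filtration $1$. A **strict disk** over $A$ is such an algebra $M$ with a differential $\delta$ which preserves the filtration and extends that of $A$.

Let $\Omega^1_M=M\otimes_AE$ and $T_M=M\otimes_AE^*$ be the relative forms and vector fields. In these two modules we place $E$ and $E^*$ in filtration $0$. If $\nabla$ is a connection on $E$ with respect to the differential of $A$, then $\delta=\nabla+v$ with $v\in T_M$.

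**2.2.** Forget $\delta$ for the moment. If $E$ has a basis $b^i$, take over $A$ the free fields $b^i,\phi^i,\psi_i,a_i$ of [MSV], §1, graded as follows.

| | $b^i$ | $\phi^i$ | $\psi_i$ | $a_i$ |
|---|---|---|---|---|
| degree | $j$ | $j+1$ | $-j-1$ | $-j$ |
| charge | $0$ | $1$ | $-1$ | $0$ |
| weight | $0$ | $0$ | $1$ | $1$ |

These fields span shifted copies of $E$ and $E^*$, and their operator products use only the pairing. So the definition makes sense for projective $E$.

In given weights and charges, the products are bidifferential operators in the zero modes of the $b^i$. They therefore extend from $\operatorname{Sym}E$ to $M$, as in [MSV], 3.1. Denote the resulting vertex algebra by $\Omega^{ch}(M/A)$.

The identity tensor of $E$ gives the elements
$$
J=\phi^i\psi_i,\qquad Q=a_i\phi^i,\qquad G=\psi_i\,\partial b^i,\qquad L=Q_0G,\tag{2.1}
$$
written here for even $b^i$. By the Wick theorem, as in [MSV], 2.2, they satisfy the topological relations with rank $\sum(-1)^j\operatorname{rk}E^j$. Put $d=Q_0$.

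The component of weight zero is the de Rham algebra of $M$ over $A$. The component of weight $1$ and charge $-1$ is $T_M[1]$, via $w\mapsto\iota_w=w^i\psi_i$.

**2.3. Lemma.** *The differential $\delta$ of $M$ extends uniquely to a derivation of $\Omega^{ch}(M/A)$ which commutes with $d$ and acts on $T_M$ by the Lie bracket. The extension satisfies*
$$
\delta^2=0,\qquad \delta G=0,\qquad \delta J=\partial(\operatorname{div}v),\tag{2.2}
$$
*where $\operatorname{div}v$ is the supertrace of the Jacobian matrix of $v$.*

The vertex algebra is generated by $M$, $T_M$ and their images under $d$. This gives uniqueness, and also $\delta^2=0$ once existence is known.

The connection $\nabla$ acts on the free fields, preserves their pairing, and kills the elements (2.1). Next, put
$$
\ell_v=\pm d\iota_v=v^ia_i+\frac{\partial v^i}{\partial b^k}\phi^k\psi_i .
$$
The zero mode of $\ell_v$ commutes with $d$. In the products of $\ell_v$ with $f\in M$ and with $\iota_w$ only single contractions occur. So this zero mode acts on $M$ and $T_M$ as the Lie derivative along $v$, and $\nabla+\ell_{v(0)}$ is the required extension.

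The subalgebra generated by $M$ and $T_M$ is commutative. Thus $w\otimes df\mapsto\iota_w\,\partial f$ is a well-defined map on $T_M\otimes_M\Omega^1_M$ which commutes with $\delta$. It sends the identity tensor to $G$, whence $\delta G=0$. Finally, skew-symmetry gives $\ell_{v(0)}J=\partial(J_{(1)}\ell_v)$, and the double contraction $J_{(1)}\ell_v$ is $\operatorname{div}v$. △

So $\Omega^{ch}(M/A)$ is a pretopological vertex algebra.

**2.4. Lemma.** *In each weight and charge, the complex $\Omega^{ch}(M/A)$ has a filtration indexed by a finite set independent of $M$. It is compatible with base change and with adding variables, and the associated graded complex is $\Phi(\Omega^1_M)$, formed over $M$.*

Filter first by the number of letters $a,\psi$ in a monomial. The associated graded object is a commutative algebra, with derivations $\partial$, $d$ and $\delta$. Filter it by the powers of the ideal $\mathfrak m$ generated by all letters other than the zero modes of the $b^i$. The result is $\operatorname{Sym}_M(\mathfrak m/\mathfrak m^2)$.

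The module $\mathfrak m/\mathfrak m^2$ is generated by
$$
\partial^kdf,\quad \partial^{k+1}f,\quad \partial^kd\iota_w,\quad \partial^k\iota_w\qquad(k\ge0).
$$
Modulo $\mathfrak m^2$, the first two expressions are derivations in $f$, and the last two are $M$-linear in $w$. They give the four kinds of summands in (0.1). The identification respects $\delta$, since $\delta$ commutes with $\partial$ and $d$. The number of letters is bounded in terms of weight and charge alone. △

**2.5.** Let $C$ be a finite dimensional acyclic complex of vector spaces. Take the algebra of 2.2 for $A=\mathbb C$ and $E=C$, without completion. As a complex it is the symmetric algebra of an acyclic complex, so its cohomology is $\mathbb C$.

Let $\tau(C)$ be the subcomplex obtained by applying $\tau_{\le p}$ in each charge $p$. Degree minus charge is additive under all products and is preserved by $d$. Hence $\tau(C)$ is a vertex subalgebra stable under $d$. It contains the cocycles $L,J,Q,G$, so it is topological of rank $0$. The projection to cohomology
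$$
\tau(C)\longrightarrow\mathbb C\tag{2.3}
$$
is a morphism of topological vertex algebras with acyclic kernel.

## §3. Independence of coordinates

**3.1.** A **disk** is a morphism $x=(A\to B)$ of complete filtered algebras with the following properties.

(a) $\operatorname{gr}^0A=\operatorname{gr}^0B$, and this algebra $R$ lives in degrees $\le0$.

(b) The $R$-module $\mathbb L(x)=\operatorname{Cone}(\operatorname{gr}^1A\to\operatorname{gr}^1B)$ is quasiisomorphic to a dg module which is free of finite rank as a graded module.

(c) The derived tensor product $R\otimes_{\operatorname{gr}A}\operatorname{gr}B$ is the derived symmetric algebra on its component $\mathbb L(x)$ of filtration degree $1$.

A morphism $x\to x'$ is a commutative square which induces a quasiisomorphism $R'\otimes^L_R\mathbb L(x)\to\mathbb L(x')$. Let $\mathbf D$ be the ordinary category of disks.

Let $N(x)$ be the cotangent complex of $B$ over $A$, formed in complete filtered modules, with its filtration lowered by one. By (c) and the graded Nakayama lemma,
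$$
\operatorname{gr}N(x)=\operatorname{gr}B\otimes^L_R\mathbb L(x).\tag{3.1}
$$
In particular, $N$ commutes with extension of scalars along morphisms of disks. For a strict disk, $\operatorname{gr}M$ is cofibrant over $\operatorname{gr}A$, so $N(A\to M)=\Omega^1_M$.

Let $\varphi:M\to B$ be a filtered map of $A$-algebras from a strict disk, and put $\bar E=R\otimes_AE$. The values of $\delta$ and $\varphi$ on $E$, taken modulo $F^2$, amount to a differential on $\bar E$ and a chain map $\bar E\to\mathbb L(x)$. The components of this map are $\varphi$ and the constant term of $\delta$. We call it the *linear part* of $\varphi$. By (c) and the same lemma, $\varphi$ is an equivalence if and only if its linear part is a quasiisomorphism.

**3.2.** Give $\Omega_k$ its Hodge filtration. Define a disk $x_k=(A_k\to B_k)$ as follows: tensor $x$ with $\Omega_k$, invert those elements of degree $0$ in $A\otimes\Omega_k$ which become units in $H^0(\operatorname{gr}^0)$, and complete. The inversion is an equivalence. It ensures that $R_k=\operatorname{gr}^0A_k$ satisfies
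$$
\delta(R_k^{-1})\subset\text{Jacobson radical of }R_k^0.\tag{3.2}
$$

For a finite simplicial set $\Sigma$, let $x_\Sigma$ and $\Omega_\Sigma$ be the limits of $x_k$ and $\Omega_k$ over its simplices. In each degree, the pieces $F^r$ and $\operatorname{gr}^r$ of $A_\bullet$ and $B_\bullet$ are simplicial modules over the simplicial ring $\Omega^0_\bullet$. This ring has $\pi_0=0$, so the modules are contractible Kan complexes.

It follows that restriction to a subcomplex of $\Sigma$ is surjective on every $F^r$, and that $\operatorname{gr}$ commutes with these limits. By induction on cells, $x\otimes\Omega_\Sigma\to x_\Sigma$ is an equivalence.

**3.3.** Fix once and for all a sequence $C_1,C_2,\dots$ of complexes $\mathbb C\xrightarrow{1}\mathbb C$, in which every pair of adjacent degrees occurs infinitely often. Put $C_{\le m}=C_1\oplus\dots\oplus C_m$.

A **model of level $m$** of $(A\to B)$ is a strict disk $M$ over $A$, with an equivalence $\varphi:M\to B$, whose generators have the following form.

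* For $j\ne0$, we have $E^j=A^0\otimes C^j_{\le m}$.
* The module $E^0$ is the image of an idempotent matrix $e$ acting on $A^0\otimes(\mathbb C^\infty\oplus C^0_{\le m})$, with finitely many nonzero entries. The matrix $e$ is part of the data.

Let $\mathcal M_m(x)_k$ be the set of models of level $m$ of $x_k$. By base change, $\mathcal M_m$ is a functor from $\mathbf D$ to simplicial sets. Adding the variables $C_{m+1}$, with $\varphi(C_{m+1})=0$, defines the *stabilization* $\mathcal M_m\to\mathcal M_{m+1}$.

**3.4. Theorem.** *For every disk $x$, the simplicial set $\operatorname{colim}_m\mathcal M_m(x)$ is contractible.*

We may assume $H^0(R)\neq0$, since otherwise all $x_k$ vanish. We show that every map from $\partial\Delta^k$ extends to $\Delta^k$ after stabilization. Let $k\ge1$ at first, and mark objects over $\partial\Delta^k$ with a prime.

Compatible models on the faces glue to a strict disk $M'$ over $A'$ with a map $\varphi':M'\to B'$. Its linear part is a quasiisomorphism, by induction on cells. The algebra $R'$ is a quotient of $R_k$, so it satisfies (3.2).

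*Step 1: acyclic modules.* Call a dg $R'$-module *finite* if its underlying graded module is a finite sum $\bigoplus R'\otimes_{R'^0}P^j[-j]$ with $P^j$ finitely generated and projective. Finite modules are cofibrant. Call such a module *elementary* if it is a sum of shifts of modules $R'\otimes(P\xrightarrow{1}P)$.

A finite acyclic module is elementary. Indeed, let $j$ be its top degree. The map $P^{j-1}\to P^j$ is onto modulo $\delta(R'^{-1})$, hence onto by (3.2). A section of it gives an elementary submodule containing $P^j$. The quotient is finite, acyclic and shorter. By induction it is elementary, hence projective, and the extension splits.

Now let $u:P\to P_1$ be a quasiisomorphism of finite modules. The graded split embedding $P\to P_1\oplus\operatorname{Cone}(1_P)$ has a finite acyclic cokernel, so it splits. Thus $u$ extends to an isomorphism $P\oplus K\cong P_1\oplus K_1$ with $K,K_1$ elementary.

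*Step 2: the linear part.* Choose a finite free $R_k$-module $P$ with a quasiisomorphism $P\to\mathbb L(x_k)$. By 3.2, its reduction $P'\to\mathbb L(x')$ is a quasiisomorphism. Step 1 gives an isomorphism
$$
g:\ \bar E'\oplus K\longrightarrow P'\oplus K_1,
$$
compatible up to homotopy with the maps to $\mathbb L(x')$. We may add the same elementary module to both sides, so we may assume that $K$ is free.

Let $W^j$ be the projective module which occurs in $K_1$ in degrees $j,j+1$. For $j\ne0$, comparison of generators of degree $j$ shows that $W^{j-1}\oplus W^j$ is stably free. Induction from both ends towards degree $0$ shows that all $W^j$ are stably free. So we may assume that $K_1$ is free too.

Both sides are now free. Give the source a basis which is the standard one in degrees $\neq0$. The matrix of $g$ is block triangular, with diagonal blocks $g_j\in GL(R'^0)$. Consider the classes of these blocks modulo elementary matrices.

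Adding to $g$ an automorphism $h$ of a free elementary module in degrees $j,j+1$ multiplies the classes of $g_j$ and $g_{j+1}$ by that of $h$. Working again from both ends, we make the classes trivial for $j\ne0$. A change of basis does the same for $j=0$. After one more enlargement, all $g_j$ are products of elementary matrices, and $K=R'\otimes(C_{m+1}\oplus\dots\oplus C_{m'})$. Stabilize $M'$, so that $K$ becomes part of $\bar E'$.

Since $R_k\to R'$ is onto, $g$ lifts to an invertible matrix over $R_k$. Use it to transport the differential from the obvious lift of $P'\oplus K_1$. We get a based free dg module $\bar E$ lifting $\bar E'$, and a quasiisomorphism $\bar E\to\mathbb L(x_k)$ which lifts the given one up to homotopy. Lift the homotopy and correct by its boundary. The linear part is now extended exactly.

*Step 3: the idempotent.* By completeness, the basis chosen in degree $0$ lifts to a basis of $E'^0$. So $e'=i'q'$ for finite matrices $i',q'$ with $q'i'=1$. Lift them to matrices $i,q$ over $A_k^0$, and put $\eta=1-qi$. This matrix vanishes on the boundary. Using new coordinates in $\mathbb C^\infty$, set
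$$
i_1=\begin{pmatrix}i\\ \eta\end{pmatrix},\qquad q_1=\big((1+\eta)q,\ \ \eta\big).
$$
Then $q_1i_1=1$. Hence $e=i_1q_1$ is an idempotent extending $e'$, and its image has a basis extending the given one. This defines $E$ and the graded algebra $M$.

*Step 4: higher terms.* Choose values of $\delta$ and $\varphi$ on the basis of $E$ which extend $\delta',\varphi'$ and have the linear part of Step 2. This is possible by 3.2. Put
$$
\alpha=\delta^2,\qquad \beta=\delta\varphi-\varphi\delta .
$$
These are derivations (the second one along $\varphi$) which vanish on $A_k$ and on the boundary. They send $E$ into $F^2$. So $\operatorname{gr}\varphi$ is a chain map, and it is a quasiisomorphism by 3.1.

Suppose that $\alpha$ and $\beta$ send $E$ into $F^r$, with $r\ge2$. The identities $[\delta,\alpha]=0$ and $\delta\beta+\beta\delta=-\varphi\alpha$ show that they define a cocycle in
$$
\operatorname{Hom}_{R_k}\big(\bar E,\operatorname{Cone}(\operatorname{gr}^r\varphi)\big).
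$$
This complex is acyclic, and it maps onto the analogous acyclic complex for the boundary. So our cocycle is the boundary of a cochain in the kernel of that map.

Lift this cochain to maps $E\to F^rM$ and $E\to F^rB_k$ vanishing on the boundary, and use them to correct $\delta$ and $\varphi$. The term quadratic in the correction sends $E$ into $F^{2r-1}\subset F^{r+1}$. So the new $\alpha,\beta$ send $E$ into $F^{r+1}$. The process converges to the required model.

For $k=0$ we only need one model. Add a free elementary module to $P$, working from both ends, so that its ranks in degrees $\ne0$ become those of $C_{\le m}$ for some large $m$. Then apply Step 4 with empty boundary. △

**3.5.** For a model $M$ of level $m$ of $x_k$, put
$$
\widetilde\Omega(M)=\lim_{l}\ \Omega^{ch}(M/A_k)\otimes\tau(C_{m+1})\otimes\dots\otimes\tau(C_l).\tag{3.3}
$$
The limit is taken along the maps (2.3), in each weight, charge and degree. This is a tower of surjective quasiisomorphisms, so the inclusion $\Omega^{ch}(M/A_k)\to\widetilde\Omega(M)$ and the projection back are quasiisomorphisms.

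Let $M^+$ be the stabilization of $M$. The obvious map $\Omega^{ch}(M/A_k)\otimes\tau(C_{m+1})\to\Omega^{ch}(M^+/A_k)$ induces a map $\widetilde\Omega(M)\to\widetilde\Omega(M^+)$ which **preserves all four elements (2.1)**.

Let $\mathbf M$ be the category of elements of the functor $(x,k,m)\mapsto\mathcal M_m(x)_k$ on $\mathbf D\times\Delta^{op}\times\mathbb N$. Then $\widetilde\Omega$ is a strict functor from $\mathbf M$ to pretopological vertex algebras.

**3.6. Theorem.** *The functor $\widetilde\Omega$ descends uniquely to a functor $\Omega^{ch}:\mathbf D\to\mathcal V$, which takes equivalences to equivalences. In each weight and charge, $\Omega^{ch}(x)$ has a natural finite filtration, and the graded object is $\Phi(N(x))$. The component of weight zero is the derived de Rham algebra $\Omega^\bullet(x)$ of $B$ over $A$, formed in complete filtered complexes.*

The projection $\mathbf M\to\mathbf D$ is a cocartesian fibration. Its fibre over $x$ has the homotopy type of $\operatorname{colim}\mathcal M_m(x)$. By 3.4 and 1.2(c), the projection is a localization.

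If we forget the elements (2.1), then $\Omega^{ch}(M/A_k)$ is itself a functor on $\mathbf M$, and its inclusion into $\widetilde\Omega(M)$ is natural. By 2.4 it has a natural filtration with graded object $\Phi(\Omega^1_M)$.

The modules $\Omega^1_M$ and $T_M$ and their perfect pairing are strictly natural. They represent $N(x_k)$ and its dual. Their associated graded modules are cofibrant, so their tensor and symmetric powers are the derived ones. We obtain natural maps
$$
\Phi(\Omega^1_M)\simeq\Phi(N(x_k))\simeq\Phi(N(x))\,\widehat\otimes\,\Omega_k\longleftarrow\Phi(N(x)).
$$
The last map is a quasiisomorphism by the Poincaré lemma, applied modulo each $F^r\Phi(N(x))$.

Hence $\widetilde\Omega$ and its filtration invert the arrows in the fibres, and descend to $\mathbf D$. The formula for the graded object shows that equivalences go to equivalences. In weight zero the same maps respect the product and $d$. △

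## §4. Localization

**4.1.** Let $X$ be a stack. For an affine scheme $U$ over $X$, consider
$$
x(U/X)=\big(DR(U)\longrightarrow DR(U/X)\big).\tag{4.1}
$$
By (1.3) it satisfies 3.1(c), with $\mathbb L(x(U/X))=\mathbb L_X|_U$. Let $\mathcal S$ be the $\infty$-category of those $U\to X$ for which 3.1(b) holds. Since $\mathbb L_X$ is perfect, $\mathcal S$ is a Zariski covering sieve.

Let $I\to\mathcal S^{op}$ be the localization of 1.2(b). Filtered algebras, with arbitrary transition maps, are algebras over a coloured operad. So (4.1) is represented by a strict diagram on $I$.

Choose this diagram objectwise cofibrant, which makes the transition maps injective, and complete it. Then put $R=\tau_{\le0}\operatorname{gr}^0A$, and replace $A,B$ by $A\times_{\operatorname{gr}^0A}R$ and $B\times_{\operatorname{gr}^0B}R$. The result is a functor $I\to\mathbf D$.

By 3.6, its composite with $\Omega^{ch}$ descends to $\mathcal S^{op}$, and up to equivalence it does not depend on the strict diagram. For any $Y\to X$ define
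$$
\Omega^{ch}_X(Y)=\lim_{U\to Y,\ U\in\mathcal S}\Omega^{ch}(x(U/X))\ \in\mathcal V.\tag{4.2}
$$
This is the **chiral de Rham complex** of $X$. If $Y\to X$ is étale, then $x(U/X)\simeq x(U/Y)$ by (1.3). So $\Omega^{ch}_X$ restricts to $\Omega^{ch}_Y$.

**4.2. Lemma.** *There is a natural equivalence $N(x(U/X))\simeq DR(U/X;\mathbb L_X)$.*

The definition of $N$ and formula (3.1) do not use 3.1(b). Consider first a map $T\to S$ of affine schemes. The structure map $\mathcal O(S)\to DR(T/S)$ induces a natural map
$$
DR(T/S)\otimes_{\mathcal O(S)}\mathbb L_S\longrightarrow N(x(T/S)).\tag{4.3}
$$
It is an equivalence. Indeed, take semifree presentations, with coordinates $s$ on $S$. Then $DR(T/S)$ is resolved over $DR(T)$ by the jet algebra $DR(T)[[b]]$ with its Grothendieck connection. The structure map lifts to $s\mapsto s+b$, and (4.3) sends the basis $ds$ to the basis $db$.

For general $X$ we get natural maps
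$$
N(x(U/X))\longrightarrow\lim_{(T\to S)\to(U\to X)}N(x(T/S))\longleftarrow DR(U/X;\mathbb L_X).
$$
The right one is an equivalence by (4.3) and Lemma 1.4 with $q=1$. So the source and target of the left one both have $\operatorname{gr}$ induced from $\operatorname{gr}^0$. On $\operatorname{gr}^0$ the left map is an equivalence, because $x(U/X)=\lim x(T/S)$ and cones commute with limits. △

**4.3. Theorem.** *For every stack $X$, formula (4.2) defines an étale sheaf of pretopological vertex algebras. In each weight and charge it has a finite filtration, and on the étale site of $X$ the graded object is $\Phi(\mathbb L_X)$. Its component of weight zero is the derived de Rham algebra of $X$. The embedding*
$$
DR(X)\longrightarrow\big(\Omega^{ch}_X(X),\ \delta+d\big)\tag{4.4}
$$
*is a quasiisomorphism, where in each weight one takes the product over all charges.*

By 3.6, 4.2 and the remark after (1.3), the graded object over $U$ is $DR(U/X;\Phi(\mathbb L_X))$. It satisfies étale descent, and the filtration is finite. So $\Omega^{ch}_X$ is a sheaf, and the restriction to $\mathcal S$ does not affect limits. Formula (1.2) now identifies the graded object.

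In weight zero, the structure maps used in (4.3) give maps of algebras with differential $d$,
$$
\lim_U\Omega^\bullet(x(U/X))\longrightarrow\lim_{T\to S}\Omega^\bullet(x(T/S))\longleftarrow\lim_{T\to S}\Omega^\bullet(S).
$$
Here $\Omega^\bullet(S)$ is the derived de Rham algebra of $S$, and the last two limits run over arrows mapping to $(X\to X)$. The first map is an equivalence by 4.2 and 1.4. The second is an equivalence by (4.3), since we may take $T=S$. The last term is by definition the de Rham algebra of $X$.

Finally, $[\delta+d,G_0]=L_0$. So, as in [MSV], 2.4, the operator $G_0/n$ contracts the total complex of weight $n>0$. △

**4.4. Theorem.** *If $X$ is a smooth variety, then on Zariski open sets $\Omega^{ch}_X$ is equivalent to the sheaf of* [MSV]*, with $\delta=0$ and degree equal to charge.*

It suffices to compare the two sheaves, naturally, on affine opens $U$ with trivial cotangent bundle. There $x(U/X)$ is represented by the map $DR(U)\to\mathcal O(U)$, with the ordinary de Rham complex.

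Let $\mathcal J$ be the algebra of jets on $U$. Consider pairs consisting of an idempotent $e$ over $R_k$ and an isomorphism of augmented algebras $\widehat{\operatorname{Sym}}(\operatorname{im}e)\cong R_k\widehat\otimes\mathcal J$. The Grothendieck connection makes each pair a model of level $0$. These pairs form a contractible simplicial set: the idempotent extends by Step 3 of 3.4, and the higher Taylor coefficients of the isomorphism lift freely. By 1.2(c), we may compute with these models only.

For them, $\Omega^{ch}(M/A_k)$ is the de Rham complex of the flat bundle with fibre $\widehat\Omega_N$ used in [MSV], 3.9, pulled back to $A_k$. Indeed, the action of vector fields in 2.3 is the infinitesimal form of [MSV], (3.17), since both commute with $d$ and they agree on $b$ and $\psi$.

The sheaf of [MSV] consists of the horizontal sections of this bundle. It maps to $\Omega^{ch}(M/A_k)$, and this map is a quasiisomorphism by 2.4 and the formal Poincaré lemma. Together with the projection $\widetilde\Omega(M)\to\Omega^{ch}(M/A_k)$, it gives the required natural equivalence in $\mathcal V$. △

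## §5. Topological structure

**5.1. Lemma.** *Let $L,J,Q,G$ be a topological structure, with $\delta$ ignored. Let $f$ be an element of weight, charge and degree $0$ which commutes with $G$. Then $L,\ J+\partial f,\ Q-\partial df,\ G$ is a topological structure of the same rank.*

The elements $f$ and $df$ are primary of weight $0$, and they commute with each other and with themselves. From $[d,G_{(n)}]=L_{(n)}$ we get, in $\lambda$-bracket notation,
$$
[J_\lambda f]=[Q_\lambda df]=0,\qquad [Q_\lambda f]=[J_\lambda df]=df,\qquad [G_\lambda df]=\partial f .
$$
The two relations that need checking are
$$
[(J+\partial f)_\lambda(Q-\partial df)]=Q-(\lambda+\partial)df+\lambda\,df=Q-\partial df,
$$
$$
[(Q-\partial df)_\lambda G]=[Q_\lambda G]+\lambda\,\partial f .
$$
The others are immediate. Total derivatives have vanishing zero modes, so $J_0$ and $Q_0$ do not change. △

**5.2.** Assume that $\mathbb L_X$ has constant rank. By (3.2), this is the rank of every model in 4.1.

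On a model we always use the connection $\nabla$ which is $e\circ\delta$ on $E^0$ and is trivial on the other generators. Then $\operatorname{div}v\in M$ is compatible with all morphisms of $\mathbf M$. By (2.2), $\partial\delta(\operatorname{div}v)=0$, so $\operatorname{div}v$ is a cocycle in $M/A_k$.

Put $\mathbf I=I\times_{\mathbf D}\mathbf M$. By 3.4 and 1.2(c), the functor $\mathbf I\to\mathcal S^{op}$ is a localization. By (1.2),
$$
TS(\mathbf I,M/A_k)\simeq\operatorname{Cone}\big(DR(X)\to R\Gamma(X,\mathcal O)\big)=F^1DR(X)[1].
$$
So $\operatorname{div}v$ defines a class $\kappa_X\in H^2(F^1DR(X))$.

**5.3. Lemma.** *If $\kappa_X=0$, then $\Omega^{ch}_X$ lifts to a sheaf with values in $\mathcal V^{top}$.*

Choose $f\in TS(\mathbf I,M/A_k)$ with $\delta f=-\operatorname{div}v$. The operator $\partial$ kills $A_k$, and $J$ is strictly natural by 3.5. So $J+\partial f$ is an element of $TS(\mathbf I,\widetilde\Omega)$, and it is a cocycle by (2.2). By 5.1 it satisfies the topological relations in every factor of the product in 1.2(d).

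Restricting it to undercategories, we make $i\mapsto TS(i/\mathbf I,\widetilde\Omega)$ a strict functor from $\mathbf I$ to topological vertex algebras. The natural map to it from $\widetilde\Omega$ is a quasiisomorphism. So this functor descends to $\mathcal S^{op}$, and the limits (4.2) may be taken in $\mathcal V^{top}$. △

**5.4.** To identify $\kappa_X$, we define a similar class for every perfect complex.

Consider triples $(A\to B,N)$, where $A\to B$ satisfies 3.1(a), and $N$ is a complete filtered $B$-module such that $\operatorname{gr}N$ is induced from $\operatorname{gr}^0N$, with $\operatorname{gr}^0N$ as in 3.1(b). A model of a triple consists of a module $E$ as in 3.3, a differential $\nabla+w$ on $B\otimes_AE$, and an equivalence $B\otimes_AE\to N$.

The proof of 3.4 applies to these models, with $\operatorname{gr}^0N$ in place of $\mathbb L(x)$ and with Step 4 starting at $r=1$.

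The supertrace of the identity $(\nabla+w)^2=0$ says that $(\operatorname{str}\nabla^2,\operatorname{str}w)$ is a cocycle in $\operatorname{Cone}(A\to B)$. It is compatible with base change and stabilization. By 1.2(c) it descends to a natural section of this cone on the category of triples. Applying this to $N=DR(U/X;\mathcal F)$, we get a class
$$
\kappa(\mathcal F)\in H^2(F^1DR(X))
$$
which commutes with pullback along all maps of stacks.

For a model $M$ of a disk, the triple $(A_k\to M,\Omega^1_M)$ is its own model, and $w$ is the Jacobian matrix of $v$. Hence $\kappa_X=\kappa(\mathbb L_X)$, by 4.2.

**5.5. Lemma.** *Up to a universal sign, $\kappa(\mathcal F)=c_1(\det\mathcal F)$.*

It is enough to consider the universal complex on the stack $\mathit{Perf}$ of [TV]; the determinant is that of [STV]. Write $h(Y)=F^1DR(Y)$. Let $\mathcal P_a\subset\mathit{Perf}$ be the substack of complexes of Tor-amplitude $[-a,0]$, so that $\mathcal P_0=\coprod BGL_n$. Call a complex *split* if it is a direct sum of shifted vector bundles.

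For a reductive group $\mathbf G$ we have $\operatorname{gr}^pDR(B\mathbf G)=(\operatorname{Sym}^p\mathfrak g^*)^{\mathbf G}[-2p]$. So $h(\mathcal P_0^r)$ has no cohomology in degrees $<2$. Its $H^2$ is the second de Rham cohomology, which is detected by maps from smooth affine varieties.

On such a variety, a split complex $\mathcal F$ acquires the shape 3.3 after adding elementary complexes. The image of $\kappa(\mathcal F)$ in de Rham cohomology is then the trace of the curvature of $E^0$, which is $\pm c_1(\det\mathcal F)$. This proves the lemma for the universal split complexes.

It remains to show that these detect $H^2h(\mathit{Perf})$. We prove by induction on $a$ that $h(\mathcal P_a\times\mathcal P_0^r)$ has no cohomology in degrees $<2$, and that its $H^2$ is detected by split complexes. The factor $\mathcal P_0^r$ is carried along unchanged, and we omit it.

Let $a\ge1$. Let $Y_k$ be the stack of diagrams
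$$
W_0\to\dots\to W_k\to\mathcal F,\qquad \mathcal F\in\mathcal P_a,
$$
where the $W_i$ are vector bundles, the maps between them are split injections, and $W_0\to\mathcal F$ is onto on $H^0$. Over an affine scheme, the category of surjections $W\to\mathcal F$ and split injections is nonempty. It is contractible, because of the natural maps $W\to W\oplus W'\leftarrow W'$. Hence $\mathcal P_a=|Y_\bullet|$ and $h(\mathcal P_a)=\operatorname{Tot}h(Y_\bullet)$.

Let $\mathcal K_i$ be the fibre of $W_i\to\mathcal F$. A point of $Y_k$ is the same as a filtered complex $\mathcal K_0\to\dots\to\mathcal K_k$ together with an arbitrary map $\mathcal K_0\to W_0$, where $\mathcal K_0\in\mathcal P_{a-1}$, and $W_0$ and the $\mathcal K_i/\mathcal K_{i-1}$ are vector bundles.

Degenerate the filtered complex to its associated graded by the Rees construction with parameter $t$, and multiply the map by $t$. We get $\rho:\mathbb A^1\times Y_k\to Y_k$. Over $\mathbb G_m$ it is isomorphic to the projection, while $\rho_0$ factors through $\mathcal P_{a-1}\times\mathcal P_0^{k+1}$.

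Pull back Hodge cohomology along $\rho$ and along the projection, taking forms relative to $\mathbb A^1$. The two maps land in the Hodge cohomology of $Y_k$ with coefficients in the vector space $\mathbb C[t]$. They agree after the split injection $\mathbb C[t]\to\mathbb C[t,t^{-1}]$, so they agree. Thus $\rho_0$ acts as the identity on Hodge cohomology, and hence invertibly on $H^*h(Y_k)$. Therefore
$$
H^*h(Y_k)\hookrightarrow H^*h(\mathcal P_{a-1}\times\mathcal P_0^{k+1}).
$$
By induction, all $h(Y_k)$ lie in degrees $\ge2$. So does $h(\mathcal P_a)$, and its $H^2$ injects into $H^2h(Y_0)$. It is therefore detected by the map $(\mathcal K,W)\mapsto\mathcal K[1]\oplus W$. This completes the induction.

Finally, $\mathit{Perf}$ is an increasing union of shifts of the $\mathcal P_a$. There is no $\lim^1$ term, since $H^1h(\mathcal P_a)=0$. △

**5.6. Theorem.** *Let $X$ be a stack of virtual dimension $N$ such that $c_1(\det\mathbb L_X)=0$ in $H^2(F^1DR(X))$. Then $\Omega^{ch}_X$ is a sheaf of topological vertex algebras of rank $N$.*

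This follows from 5.3, 5.4 and 5.5. △

**5.7.** The hypothesis holds if some positive power of $\det\mathbb L_X$ is trivial. This is the case when $\mathbb L_X^*\simeq\mathbb L_X[2n]$, hence for shifted symplectic stacks of even shift.

For a smooth variety, the hypothesis says that the canonical bundle has a flat connection, and it is also necessary. Indeed, in a coordinate chart any topological structure differs from (2.1) by an element
$$
j=u^ia_i+u^i_k\phi^k\psi_i+\theta_i\,\partial b^i
$$
with $j_{(0)}=0$. Applying $j_{(0)}$ to $b$, $\phi$ and $a$ in turn, we find that $u^i=0$, that $u^i_k=0$, and that the form $\theta_i\,db^i$ is closed. By [MSV], (4.1b), these forms define a flat connection on the canonical bundle.

## §6. Classifying stacks

**6.1.** Let $\mathbf G$ be a connected reductive group with Lie algebra $\mathfrak g$. The Chevalley–Eilenberg algebra $\Lambda\mathfrak g^*$ is a strict disk over $\mathbb C$. Its vertex algebra $\mathcal W=\Omega^{ch}(\Lambda\mathfrak g^*/\mathbb C)$ is the semi-infinite Weil complex of [FF], and $\delta$ is the BRST differential.

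The contractions with elements of $\mathfrak g$ are constant vector fields on this disk, and they act on $\mathcal W$ as in 2.3. Let $\mathcal W_{bas}$ be the subalgebra of $\mathbf G$-invariant elements killed by them. This is the relative BRST complex of the $\beta\gamma$-system on $\mathfrak g\oplus\mathfrak g^*$. Up to a twist of the conformal vector, its cohomology is the vertex algebra attached in [B+] to $N=4$ super Yang–Mills theory.

**6.2. Theorem.** *The global sections of $\Omega^{ch}_{B\mathbf G}$ are equivalent to $\mathcal W_{bas}$ in $\mathcal V$.*

Embed $\mathbf G$ in $GL_r$. Let $P_n$ be the variety of pairs of linear maps $i:\mathbb C^r\to\mathbb C^n$ and $q:\mathbb C^n\to\mathbb C^r$ with $qi=1$. The quotients $U_n=P_n/\mathbf G$ form an increasing sequence of smooth affine varieties over $B\mathbf G$. By (1.3),
$$
DR(U_n/B\mathbf G;\mathcal F)=(DR(P_n)\otimes\mathcal F)^{\mathbf G}.
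$$
The connectivity of $P_n$ tends to infinity, so the limit of these complexes is $\mathcal F^{\mathbf G}$. By the filtration of 4.3, the global sections of $\Omega^{ch}_{B\mathbf G}$ are $\lim_n\Omega^{ch}_{B\mathbf G}(U_n)$.

An invariant projection of the form $q\,\delta i$ to $\mathfrak g$ is a connection on $P_n$. It makes $DR(P_n)^{\mathbf G}=(DR(P_n)\otimes\Lambda\mathfrak g^*)_{bas}$ a strict disk over $DR(U_n)$, generated by the coadjoint bundle in degree $1$. Its vertex algebra is
$$
V_n=(DR(P_n)\otimes\mathcal W)_{bas}.
$$
Indeed, in a local trivialization both are $DR(U_n)\otimes\mathcal W$, and in both a change of trivialization acts through the same affine transformation of $\mathfrak g[1]$. On the graded factors of 2.4, the natural map $\mathcal W_{bas}\to V_n$ has the form $\mathcal F^{\mathbf G}\to(DR(P_n)\otimes\mathcal F)^{\mathbf G}$. Hence $\mathcal W_{bas}\simeq\lim V_n$.

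It remains to compare $V_n$ with $\Omega^{ch}_{B\mathbf G}(U_n)$. Our strict disk is not a model, since its generators of degree $1$ need not be free. However, the coadjoint bundle is a direct summand of $\operatorname{End}(\operatorname{im}iq)$, and hence of the trivial bundle $\operatorname{End}(\mathbb C^n)$. Let $W_n$ be the complement.

Adjoin generators $W_n$ in degree $0$, and adjoin freely their differentials. Choose $m$ such that exactly $n^2$ of $C_1,\dots,C_m$ live in degrees $0,1$, and adjoin the remaining ones. The resulting disk $M_n$ restricts to a model of level $m$ on all small opens of $U_n$. Moreover, $M_{n+1}|_{U_n}$ is a stabilization of $M_n$. So the algebras $\widetilde\Omega(M_n)$ compute the tower $\Omega^{ch}_{B\mathbf G}(U_n)$.

The new generators form a bundle $K_n$ of acyclic complexes with a connection. The differential on them is the sum of the connection, the fibre differential, and a curvature term which lowers the fibre degree. So it preserves the fibrewise truncation $\tau(K_n)$ of 2.5 and its acyclic augmentation ideal. We obtain maps of pretopological vertex algebras
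$$
V_n\longleftarrow\lim_l\ V_n\otimes_{DR(U_n)}\tau(K_n)\otimes\tau(C_{m+1})\otimes\dots\otimes\tau(C_l)\longrightarrow\widetilde\Omega(M_n).
$$
They are quasiisomorphisms, since the complex $V_n$ maps quasiisomorphically to all three terms. They commute with restriction and with stabilization. Passing to the limit over $n$ proves the theorem. △
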